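\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Flows for drifts with less than one derivative]{Quasi-Invariant Stochastic Flows on Riemannian Manifolds for Drifts with Less than One Derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

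\begin{abstract}
We prove that a Stratonovich SDE on a compact Riemannian manifold, driven by arbitrary smooth and possibly degenerate vector fields, generates a unique almost everywhere invertible quasi-invariant flow when its drift satisfies the DiPerna--Lions--Ambrosio conditions modulo derivatives in the directions of the noise. Under H\"ormander's condition of step $r$, this covers drifts of bounded divergence in $L^p_tW^{\alpha,p}_x$, where $1\le p\le2$ and $\alpha=1-\frac{2(p-1)}{rp}$; for $p=2$ the space is $L^2_tH^{1-1/r}_x$. These exponents are optimal for every system that has step $r$ on an open set.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian manifold of dimension $d\ge2$ without boundary, and let $\nu$ be its Riemannian measure. We study the Stratonovich equation
\begin{equation}\label{SDE}
\dif x_t=X_0(t,x_t)\,\dif t+X_k(x_t)\circ\dif W^k_t,\qquad t\in[0,T],
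\end{equation}
where $W$ is an $m$-dimensional Brownian motion, $X_1,\dots,X_m$ are smooth vector fields, and the drift $X_0$ is rough. Repeated indices are summed, and $k$ runs from $1$ to $m$.

Two theories produce a flow for \eqref{SDE}. The first draws no benefit from the noise. DiPerna and Lions \cite{DL} constructed almost everywhere flows of ODEs with $W^{1,1}$ drift of bounded divergence, Ambrosio \cite{Am} reached $BV$, and Crippa and De Lellis \cite{CD} found a direct Lagrangian approach. Zhang \cite{Zh} carried the theory over to \eqref{SDE} on compact manifolds, for bounded $W^{1,p}$ drifts with $p>1$. Euclidean results include \cite{FLT,Zh2,PS}, the $BV$ theorem of Li and Luo \cite{LiLuo}, and \cite{Fi,LL,Tr} for the laws of solutions. For general degenerate noise, these works require a full derivative of the drift.

The second theory rests on the noise. When the noise is elliptic, the drift needs no derivative \cite{Zv,Ve,KR,FGP}, and Hess-Childs and Rowan \cite{HR} showed that pathwise uniqueness fails at every negative H\"older exponent. Zvonkin's method has been extended to degenerate noises of special structure, such as kinetic equations and Kolmogorov chains \cite{Ch,CHM} and Carnot groups \cite{Na}. It requires H\"older continuity or high integrability.

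How much regularity of the drift can a given noise replace? We answer with one criterion, which assumes neither ellipticity nor a bracket condition. The derivative of $X_0$ has to be of DiPerna--Lions--Ambrosio type only \emph{modulo terms $X_kg_k$ with $g_k\in L^2$}. Its divergence has to be bounded only \emph{modulo terms $X_kh^k$ with $h^k$ bounded}. Without noise this is Ambrosio's theorem. With elliptic noise it covers bounded measurable drifts and divergence-free $L^2$ drifts. Under H\"ormander's condition it gives the exact Sobolev threshold for $1\le p\le2$, endpoint included.

As in \cite{CD,Zh}, we follow the logarithm of the distance between two solutions, here started at distance about $\eps$. The terms $X_kg_k$ are integrated by parts against the law of the pair. This costs the square root of the Fisher information of that law in the directions $X_k\oplus X_k$. The Fisher information is bounded by the initial entropy, which is $O(\log\frac1\eps)$. So these terms change the logarithm by $O((\log\frac1\eps)^{1/2})$, too little to separate the solutions. A second point is that the entropy bound holds for every bounded weak solution of the Fokker--Planck equation, without the a priori regularity assumed in \cite{LL}.

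Several tools are borrowed. The commutator identity is that of Ambrosio and Trevisan \cite{AT}. The treatment of $L^1$ derivatives follows Jabin \cite{Ja}, and anisotropic distances based on Alberti's theorem were used by Nguyen \cite{Ng}. Conditioning is read as a drift of finite energy, after F\"ollmer \cite{Fo}. Terms $X_kg_k$ form the $H^{-1}$ space of Kipnis and Varadhan \cite{KV}, and Fisher information controls singular drifts in \cite{FHM}. Our counterexample is a cascade in time, as in Depauw \cite{De}, made of random fields, as in \cite{HR}.

Section 2 states the results. Section 3 contains the analytic estimates, and Section 4 constructs the flow and proves its uniqueness. Optimality is proved in Section 5.

\section{Main Results}

We scale the metric $\fg$ so that $\nu(M)=1$. Unless a domain is given, $L^p$ and $\|\cdot\|_p$ refer to $[0,T]\times M$. We assume $X_0\in L^1$, and write $\cL=X_0+\frac12X_kX_k$ and $X^*\varphi=-X\varphi-\varphi\Div X$.

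\begin{definition}\label{Def}
Let $W$ be a Brownian motion on a filtered probability space satisfying the usual conditions. A continuous adapted process $x_t$ with $x_0$ of law $\nu$ is a {\bf regular solution} of \eqref{SDE} if:
\begin{enumerate}[\bf(A)]
\item $\int_0^T|X_0(s,x_s)|\dif s<\infty$ almost surely, and for all $\varphi\in C^\infty(M)$,
$$
\varphi(x_t)=\varphi(x_0)+\int_0^t\cL\varphi(s,x_s)\dif s+\int_0^tX_k\varphi(x_s)\dif W^k_s.
$$
\item For each $\delta>0$ there are an event $A$ with $P(A)\ge1-\delta$ and a number $L\ge1$ such that
\begin{equation}\label{Comp}
P(A\cap\{x_t\in E\})\le L\nu(E)\quad\text{for all $t\le T$ and all Borel $E\subset M$.}
\end{equation}
\end{enumerate}
Let $(\Omega,P)$ be the Wiener space. A {\bf $\nu$-almost everywhere stochastic flow} is a regular solution $x_t(\omega,x)$ on $(\Omega\times M,P\times\nu)$, adapted to the filtration generated by $x$ and $W$, with $x_0(\omega,x)=x$.
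\end{definition}

The flows of \cite{Zh} satisfy {\bf(B)} with $A$ equal to the whole space, so uniqueness below holds in a larger class. We attach to the noise the space of distributions
$$
\cN=\{G+X_kg_k:\ G\in L^1,\ g_k\in L^2\},\qquad \|F\|_{\cN}=\inf\Big(\|G\|_1+\sum_k\|g_k\|_2\Big).
$$
It is stable under multiplication by smooth functions, and smooth functions are dense in it. A tensor belongs to $\cN$ if its contractions with smooth tensors do. Our hypotheses are the following.
\begin{enumerate}[\bf(H1)]
\item $\Div X_0=f+X_kh^k$, where $K:=\int_0^T(\|f_t\|_\infty+\|h_t\|_\infty^2)\dif t<\infty$.
\item $\nabla X_0-\mu\in\cN$ for a finite measure $\mu=\mu_t\,\dif t$ with values in $\mathrm{End}(TM)$, possibly zero, such that $\dif\mu/\dif|\mu|$ is nilpotent $|\mu|$-almost everywhere.
\end{enumerate}

\begin{theorem}\label{Main}
Under {\bf(H1)} and {\bf(H2)}, equation \eqref{SDE} has a $\nu$-almost everywhere stochastic flow $x_t(\omega,x)$ with the following properties.
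\begin{enumerate}[(i)]
\item Every regular solution $\hat x$, on any probability space, satisfies $\hat x_t=x_t(W,\hat x_0)$ almost surely.
\item For each $t$ and almost every $\omega$, the map $x_t(\omega,\cdot)$ is invertible up to null sets. The image of $\nu$ under its inverse is $J_t\nu$, where
\begin{equation}\label{Jac}
J_t=\exp\Big\{\int_0^t\Div X_0(s,x_s)\dif s+\int_0^t\Div X_k(x_s)\circ\dif W^k_s\Big\},
\end{equation}
and $\E\int_M(J_t^q+J_t^{-q})\dif\nu<\infty$ for all $q\ge1$.
\item If drifts $X_0^n$ satisfy {\bf(H1)} and {\bf(H2)}, with $K$ bounded in $n$, and $X_0^n\to X_0$ in $L^1$, then their flows converge to $x_t$ in $(P\times\nu)$-measure, uniformly in $t$.
\end{enumerate}
\end{theorem}

The first integral in \eqref{Jac} is the limit in probability of $\int_0^t(f_n+X_kh_n^k)(s,x_s)\dif s$, for any smooth $f_n\to f$ in $L^1$ and $h_n\to h$ in $L^2$. When $h=0$ it is the ordinary integral.

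\begin{remark}\rm
Condition {\bf(H2)} holds in each of the following cases.
\begin{enumerate}[(a)]
\item The noise is arbitrary, $X_0\in L^1_tBV_x$ and $\Div X_0\in L^1$. By Alberti's theorem \cite{Al}, the singular part of $\nabla X_0$ has a density of rank one. This density is traceless, hence nilpotent.
\item The $X_k$ span $TM$ and $X_0\in L^2$. In this case {\bf(H1)} holds for the sum of a field in $L^2_tL^\infty_x$ and a field of bounded divergence.
\item $M=M_1\times M_2$, the $X_k$ span $TM_1$, $X_0\in L^2$, and the derivatives of $X_0$ along $M_2$ are integrable.
\end{enumerate}
One may also add to $X_0$ any field whose derivative lies in $\cN$.
\end{remark}

Let $\mathcal D^j_x\subset T_xM$ be spanned by the brackets of $X_1,\dots,X_m$ of length at most $j$, with $\mathcal D^0_x=\{0\}$. We write $W^{\alpha,p}$ for the Sobolev--Slobodeckij spaces and put
$$
\alpha_p=1-\frac{2(p-1)}{rp},\qquad 1\le p\le2.
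$$

\begin{corollary}\label{Hor}
Suppose that $\mathcal D^r_x=T_xM$ for all $x$. If $X_0$ satisfies {\bf(H1)} and belongs to $L^p([0,T];W^{\alpha_p,p})$ for some $p\in[1,2]$, then the conclusions of Theorem \ref{Main} hold.
\end{corollary}

For example, half a derivative in $L^2$ suffices on a contact manifold whose contact distribution is spanned by the $X_k$.

\begin{theorem}\label{Sharp}
Suppose that $\mathcal D^r_x=T_xM$ for all $x$, and that $\mathcal D^{r-1}_x\ne T_xM$ on a nonempty open set. Let $p\in[1,2]$ and $\alpha<\alpha_p$. There is a divergence-free drift
$$
X_0\in L^p([0,T];W^{\alpha,p})\cap L^1([0,T];C^0)
$$
for which \eqref{SDE} has two regular solutions, with the same initial point and the same Brownian motion, that differ with positive probability.
\end{theorem}

We assume smooth noise fields, whereas \cite{Zh} allows $C^2$ fields. Brackets involving the drift are not used, so the kinetic results of \cite{Ch,CHM} are not included.

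\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$, and $C_d$ for constants that depend only on the dimension. Put $[\varphi]=\|\varphi\|_\infty+\sum_k\|X_k\varphi\|_2$. For $F\in\cN$ and $\varphi$ smooth in $x$,
\begin{equation}\label{Dual}
|\langle F,\varphi\rangle|\lesssim\|F\|_{\cN}[\varphi].
\end{equation}

\subsection{Metrics adapted to the singular part}

Let $|\mu|_{\fg}$ be the total variation of $\mu$, computed with the operator norm of $\fg$.

\begin{lemma}\label{Metric}
Assume {\bf(H2)} and let $\delta>0$. There are a finite partition of $[0,T]$ into intervals $I_i$, and smooth metrics $\fg_i$ with Riemannian measure $\nu$, such that $\sum_i|\mu|_{\fg_i}(I_i\times M)\le\delta$. For the Levi-Civita connection of each $\fg_i$ we still have $\nabla X_0-\mu\in\cN$.
\end{lemma}

\begin{proof}
The inner product $\fg(e^S\cdot,\cdot)$, with $S$ symmetric and traceless, has the same volume as $\fg$. A nilpotent endomorphism is strictly triangular in some orthonormal basis, so a suitable diagonal $S$ makes its norm as small as we wish. We can therefore choose a measurable $S(t,x)$ for which the total variation of $\mu$ is at most $\delta/2$.

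Replace $S$ by $0$ where it is very large. Then approximate it, boundedly and $|\mu|$-almost everywhere, by fields that are smooth in $x$ and piecewise constant in $t$. Dominated convergence gives the first claim. A change of connection adds an $L^1$ term to $\nabla X_0$, which gives the second.
\end{proof}

\subsection{A commutator estimate}

Fix a smooth metric $\fg$ with Riemannian measure $\nu$, and a time interval $I$. In this subsection integrals and norms are taken over $I\times M$. Let $P_s=e^{s\Delta}$ for $0<s\le1$, and let $V$ be a smooth vector field. We use two standard facts.
\begin{itemize}
\item The operators $P_s$, $s^{1/2}VP_s$ and $s\Delta P_s$ are uniformly bounded on $L^\infty$. For small $s$, depending on $\fg$, one has $|\nabla P_s\varphi|\le s^{-1/2}\|\varphi\|_\infty$ \cite[Theorem 4.7.2]{BGL}.
\item These operators form a bounded set of pseudodifferential operators of order zero \cite[Chapter XII]{Ta}. Thus they, and their iterated commutators with smooth vector fields, are uniformly bounded on $L^2$. In particular $[X_k,P_s]\to0$ strongly as $s\to0$.
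\end{itemize}
For bounded $\varphi$ and $\psi$ define
\begin{align*}
D_\varphi(s)&=\|\varphi\|_\infty+\sup_{s\le\sigma\le1}\sum_k\|X_kP_\sigma\varphi\|_2,\\
R_s(\varphi,\psi)&=\int\psi X_0P_s\varphi+\int\varphi X_0P_s\psi+\langle\Div X_0,P_s\varphi\,P_s\psi\rangle.
\end{align*}

\begin{lemma}\label{Comm}
Assume {\bf(H1)} and {\bf(H2)}. Then
\begin{equation}\label{C1}
|R_s(\varphi,\varphi)|\lesssim\|\varphi\|_\infty\int_0^s\frac{D_\varphi(\sigma/2)}{\sqrt{\sigma(s-\sigma)}}\,\dif\sigma.
\end{equation}
If $[\psi]<\infty$ and $\sup_s[\varphi_s]<\infty$, then
\begin{equation}\label{C2}
\limsup_{s\to0}|R_s(\varphi_s,\psi)|\le2\pi|\mu|_{\fg}(I\times M)\,\|\psi\|_\infty\sup_s\|\varphi_s\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
For $0<\sigma<s$ let $u=P_{s-\sigma}\varphi$ and $v=P_\sigma\psi$, and put
$$
\Gamma(\sigma)=\int vX_0u+\langle\Div X_0,uP_s\psi\rangle=-\int uX_0v+\int X_0\big(u(v-P_s\psi)\big).
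$$
The first expression gives the limit at $\sigma=0$. The last integral is $O((s-\sigma)^{1/2})$ for fixed $s$, so the second expression gives the limit at $\sigma=s$. We find $R_s(\varphi,\psi)=\Gamma(0+)-\Gamma(s-)$. Differentiation and integration by parts yield
\begin{equation}\label{Gam}
-\Gamma'=\langle\nabla X_0,\nabla u\otimes\nabla v+\nabla v\otimes\nabla u\rangle-\langle\Div X_0,\fg(\nabla u,\nabla v)+(v-P_s\psi)\Delta u\rangle.
\end{equation}

For small $s$, the contribution of $\mu$ to \eqref{Gam} is at most
$$
2|\mu|_{\fg}(I\times M)\|\varphi\|_\infty\|\psi\|_\infty(\sigma(s-\sigma))^{-1/2},
$$
and for all $s\le1$ this holds up to a constant. The last factor has integral $\pi$.

The rest of \eqref{Gam} is a finite sum of terms $\langle F,\Phi_\sigma\rangle$ with $F\in\cN$. Here $\Phi_\sigma$ is either $(Vu)(V'v)$, with $V,V'$ smooth vector fields, or $(v-P_s\psi)\Delta u$. Write $P_\sigma=P_{\sigma/2}P_{\sigma/2}$ and commute $X_k$ past the first factor. This gives
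$$
[VP_\sigma\varphi]\lesssim\sigma^{-1/2}D_\varphi(\sigma/2),\qquad[\Delta P_\sigma\varphi]\lesssim\sigma^{-1}D_\varphi(\sigma/2).
$$
We also have $v-P_s\psi=-\int_\sigma^s\Delta P_{\sigma'}\psi\,\dif\sigma'$ and $\log(s/\sigma)/(s-\sigma)\le(\sigma(s-\sigma))^{-1/2}$. In both cases, therefore,
\begin{equation}\label{Phi}
[\Phi_\sigma]\lesssim\frac{\|\varphi\|_\infty D_\psi(\sigma/2)+\|\psi\|_\infty D_\varphi((s-\sigma)/2)}{\sqrt{\sigma(s-\sigma)}}.
\end{equation}
Together with \eqref{Dual}, this proves \eqref{C1}.

For \eqref{C2} we must show that $\int_0^s\langle F,\Phi_\sigma\rangle\dif\sigma\to0$. The numerator in \eqref{Phi} is now bounded, so by density we may take $F$ smooth. Since $\sigma^{1/2}V'P_\sigma\psi$ and $\sigma\Delta P_\sigma\psi$ tend to zero in $L^2$, we have $\|\Phi_\sigma\|_1=o(1)(\sigma(s-\sigma))^{-1/2}$ as $s\to0$. The claim follows.
\end{proof}

\subsection{Fisher information of weak solutions}

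For $\rho\ge0$ put $\cI(\rho)=\sum_k\int_0^T\!\int_M|X_k\rho|^2/\rho$, with the convention $0/0=0$.

\begin{proposition}\label{Fisher}
Assume {\bf(H1)} and {\bf(H2)}. Let $\rho_t\ge0$ be uniformly bounded, with $\int\rho_t\dif\nu\le1$. Suppose that for all $t$ and all $\varphi\in C^\infty(M)$,
\begin{equation}\label{FP}
\int_M\varphi\rho_t=\int_M\varphi\rho_0+\int_0^t\!\!\int_M(\rho\,\cL\varphi+j_kX_k\varphi),\qquad\text{where }\int_0^T\!\!\int_M\frac{|j|^2}\rho\le1.
\end{equation}
Then $X_k\rho\in L^2$ and $\cI(\rho)\le C(1+\log^+\|\rho_0\|_\infty)$. The constant depends only on $M$, $X_1,\dots,X_m$, $T$ and $K$.
\end{proposition}

\begin{proof}
\emph{Step 1: $X_k\rho\in L^2$.} Constants in this step may depend on $\rho$ and $X_0$. Let $\rho^s=P_s\rho$, $s\le\frac12$, and $D=D_\rho$. Note that $j\in L^2$. By \eqref{FP},
$$
\tfrac12\int_M\big((\rho^s_T)^2-(\rho^s_0)^2\big)=\int_0^T\!\!\int_M(\rho\,\cL P_s\rho^s+j_kX_kP_s\rho^s).
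$$
For $X=X_k$ we have $X^2P_s=(XP_s+[X,P_s])X+[X,[X,P_s]]$, and $P_sX^*\rho+X\rho^s$ is bounded in $L^2$. Hence
$$
\int\!\!\int\rho X^2P_s\rho^s=-\|X\rho^s\|_2^2+O(1+\|X\rho^s\|_2).
$$
The term containing $j_k$ is $O(1+\|X_k\rho^s\|_2)$. It follows that
\begin{equation}\label{En}
\sum_k\|X_k\rho^s\|_2^2\lesssim1+\Big|\int\!\!\int\rho X_0P_{2s}\rho\Big|.
\end{equation}

The right side is $O(s^{-1/2})$ because $X_0\in L^1$. So $D(s)\lesssim s^{-1/4}$, and
$$
N_\eta=\sup_s\frac{D(s)}{1+\eta s^{-1/4}}<\infty\qquad\text{for every }\eta>0.
$$
On the other hand,
$$
2\int\!\!\int\rho X_0P_{2s}\rho=R_{2s}(\rho,\rho)-\langle\Div X_0,(P_{2s}\rho)^2\rangle.
$$
By \eqref{Dual}, \eqref{C1} and \eqref{En}, we get $D(s)^2\lesssim(1+N_\eta)(1+\eta s^{-1/4})$, uniformly in $\eta$. Thus $N_\eta^2\lesssim1+N_\eta$. Letting $\eta\to0$ shows that $D$ is bounded, so $X_k\rho\in L^2$.

\emph{Step 2: the entropy inequality.} Fix $a\in(0,1)$, and put
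$$
\beta(z)=(z+a)\log(z+a),\qquad\cI_a=\sum_k\int_0^T\!\!\int_M\frac{|X_k\rho|^2}{\rho+a}.
$$
Take $I_i$ and $\fg_i$ from Lemma \ref{Metric}. On $I_i$ we use the heat semigroup of $\fg_i$, and set $\varphi_s=\beta'(\rho^s)$. The increment of $\int_M\beta(\rho^s_t)$ over $I_i$ equals
$$
\int_{I_i}\!\int_M\big(\tfrac12X_k^*\rho+j_k\big)X_kP_s\varphi_s+R_s(\varphi_s,\rho)+\langle\Div X_0,\beta(\rho^s)-\rho^sP_s\varphi_s\rangle.
$$
As $s\to0$, we have $\rho^s\to\rho$ and $P_s\varphi_s\to\beta'(\rho)$ boundedly in measure. By Step 1, their $X_k$-derivatives converge in $L^2$. We apply \eqref{C2}, sum over $i$, and let $\delta\to0$ in Lemma \ref{Metric}. The result is
$$
\int_M\big(\beta(\rho_T)-\beta(\rho_0)\big)=\int_0^T\!\!\int_M\Big\{\big(\tfrac12X_k^*\rho+j_k\big)\frac{X_k\rho}{\rho+a}+f\gamma(\rho)+h^kX_k^*\gamma(\rho)\Big\}.
$$
Here $\gamma(z)=a\log(1+z/a)-z$ differs from $\beta(z)-z\beta'(z)$ by a constant, which $\Div X_0$ annihilates.

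We have $|\gamma(z)|\le z$ and $|\gamma'(z)|=z/(z+a)$. By the Cauchy--Schwarz inequality, the right side is at most $-\frac12\cI_a+C(1+\cI_a^{1/2})$, with $C$ as in the statement. The left side is at least $-1-(1+a)\log^+(\|\rho_0\|_\infty+a)$. Now let $a\to0$.
\end{proof}

\subsection{The logarithm of the distance}

On $M\times M$ put $Z_k=X_k\oplus X_k$, and define $\cI$ with these fields. Fix $\fg$ and $I$ as in Subsection 3.2, and embed $(M,\fg)$ isometrically in a Euclidean space. For $0<\eps<\frac12$ put
$$
\ell(x,y)=\log\Big(1+\frac{|x-y|^2}{\eps^2}\Big),\qquad\omega(x,y)=\frac{2(x-y)}{|x-y|^2+\eps^2}.
$$
The $X_k$ are smooth, so $Z_k|x-y|=O(|x-y|)$. Direct differentiation gives, uniformly in $\eps$,
\begin{equation}\label{Ell}
|\omega|+|Z_k\omega|\lesssim\frac1{|x-y|+\eps},\qquad|Z_k\ell|+|Z_kZ_k\ell|\lesssim1.
\end{equation}

\begin{lemma}\label{Two}
Assume {\bf(H2)}. Let $\rho\ge0$ be bounded on $I\times M\times M$, with $Z_k\rho\in L^2$, and suppose that both marginals of each $\rho_t$ are at most $L$. Then
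$$
\Big|\int_I\!\int_{M\times M}\rho\,(X_0\oplus X_0)\ell\Big|\le\big(C_dL|\mu|_{\fg}(I\times M)+o(1)\big)\log\frac1\eps+C\,\cI(\rho)^{1/2}.
$$
Neither $C$ nor the quantity $o(1)$, which tends to zero with $\eps$, depends on $\rho$.
\end{lemma}

\begin{proof}
Let $u$ denote $X_0$, viewed as a function with values in the ambient space. Then $(X_0\oplus X_0)\ell=\omega\cdot(u(x)-u(y))$. The region away from the diagonal contributes $O(1)$.

Near the diagonal we use a partition of unity by functions $\chi(x,y)\ge0$, each supported in the square of a small coordinate ball. We require the coordinates to extend to a ball ten times larger, on which they distort lengths and distances by at most a factor $2$. We may assume that $\omega$ vanishes near the diagonal. Indeed, multiplication by a cutoff function of $|x-y|/a$ preserves the bounds on $\omega$ in \eqref{Ell}, and we can let $a\to0$ at the end.

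Work in one chart, with $R=|x-y|$. Fix a smooth probability density $\eta$ supported in the unit ball, and put
$$
e=\tfrac12(y-x)+R\zeta,\qquad u_\lambda(x,y)=\int u(x+\lambda e)\eta(\zeta)\dif\zeta.
$$
The function $u_1$ is symmetric in $x$ and $y$, and $u_\lambda\to u(x)$ in $L^1$ as $\lambda\to0$. By symmetry, it suffices to integrate
\begin{equation}\label{Av}
\chi\,\omega\cdot\partial_\lambda u_\lambda=\chi\,\omega\cdot\int e^i(\partial_iu)(x+\lambda e)\eta(\zeta)\dif\zeta
\end{equation}
against $\rho$ and over $\lambda\in(0,1)$. The distribution $\partial_iu$ is the sum of a measure dominated by $C_d|\mu|_{\fg}$, an $L^1$ function, and terms $X_kg$ with $g\in L^2$.

The contribution of the measure to \eqref{Av} is at most
$$
C_d\,\chi\,\frac R{R+\eps}\frac{|\mu_t|_{\fg}(B(x,2\lambda R))}{(\lambda R)^d}\le C_d\,\chi\int_{\dist(x,w)\le R_0}\frac{\min\{1,\dist(x,w)/(\lambda\eps)\}}{\dist(x,w)^d}\,|\mu_t|_{\fg}(\dif w).
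$$
The radius $R_0$ is as small as we like, and the last integral does not depend on $y$ or on the chart. Its kernel has $\nu$-integral in $x$ at most $C_d\log(2+1/(\lambda\eps))$. Summing over the charts and integrating, we obtain $C_dL|\mu|_{\fg}(I\times M)\log\frac1\eps$.

The $L^1$ function is the sum of a bounded function and a function of arbitrarily small norm. The former contributes $O(1)$, and the latter is estimated like the measure. So the $L^1$ function contributes $o(\log\frac1\eps)$.

Finally consider a term $Xg$ with $X=X_k$, and write $Z=Z_k$. Let $\mathcal Mg$ be the Hardy--Littlewood maximal function of $g$ in the chart, and put
$$
\Gamma(x,y)=\chi\,\omega\cdot\int e^ig(x+\lambda e)\eta(\zeta)\dif\zeta,\qquad|\Gamma|\lesssim\mathcal Mg(x).
$$
When $Z$ falls on $\chi\omega$ or on $e^i$, the result is $O(\mathcal Mg(x))$, because $Ze=O(R)$. Moreover,
$$
Z\big(g(x+\lambda e)\big)=(Xg)(x+\lambda e)+\frac E{\lambda R}\cdot\nabla_\zeta\big(g(x+\lambda e)\big),
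$$
where $E=X(x)+\lambda Ze-X(x+\lambda e)$ satisfies $|E|+|\nabla_\zeta E|\lesssim\lambda R$. An integration by parts in $\zeta$ shows that the contribution of $Xg$ to \eqref{Av} is $Z\Gamma+O(\mathcal Mg(x))$, uniformly in $\lambda$. Its integral against $\rho$ is bounded by a constant times
$$
\int\mathcal Mg(x)\,(|Z\rho|+\rho)\lesssim L^{1/2}\|g\|_2\big(\cI(\rho)^{1/2}+L^{1/2}\big).\qedhere
$$
\end{proof}

\subsection{Smooth drifts}

We call a drift $c$ \emph{smooth with constant $K$} if it is smooth in $(t,x)$ and satisfies {\bf(H1)} with smooth $f,h$ and constant at most $K$. Such a drift generates a flow of diffeomorphisms $\Phi_{s,t}$. The Jacobian $J_t$ of $\Phi_t=\Phi_{0,t}$ is given by \eqref{Jac}, with $c$ in place of $X_0$ \cite{Ku}.

\begin{lemma}\label{Mom}
For every $q\ge1$, $\E\int_M\sup_{t\le T}(J_t^q+J_t^{-q})\dif\nu\le C(q,K)$.
\end{lemma}

\begin{proof}
The only term of $\log J_t$ whose supremum does not obviously have all exponential moments is $A_t=\int_0^t(X_kh^k)(s,\Phi_s)\dif s$. For $\lambda\in\R$ consider the Feynman--Kac operators
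$$
Q^\lambda_{s,t}\varphi=\E\Big[\varphi(\Phi_{s,t})\exp\Big(\lambda\int_s^t(X_kh^k)(\sigma,\Phi_{s,\sigma})\dif\sigma\Big)\Big].
$$
Put $a(t)=1+\|f_t\|_\infty+\|h_t\|_\infty^2$. For smooth $v$,
\begin{align*}
\int_Mv\big(\tfrac12X_kX_k+c+\lambda X_kh^k\big)v&=\int_M\Big\{\tfrac12X_k^*v\,X_kv-\tfrac12fv^2+(\lambda-\tfrac12)h^kX_k^*(v^2)\Big\}\\
&\le C(1+\lambda^2)a(t)\int_Mv^2,
\end{align*}
where $X_kh^k$ acts by multiplication. Hence $Q^\lambda_{s,t}$ has norm at most $\exp\{C(1+\lambda^2)\int_s^ta\}$ on $L^2(M)$. By the Markov property,
$$
\E\int_Me^{\lambda(A_t-A_s)}\dif\nu=\int_MQ^0_{0,s}Q^\lambda_{s,t}1\,\dif\nu\le C\exp\Big(C\lambda^2\int_s^ta\Big).
$$
So $A$ has sub-Gaussian increments for the metric $(\int_s^ta)^{1/2}$. By chaining, $\sup_t|A_t|$ has Gaussian tails, with constants controlled by $\int_0^Ta\le T+K$.
\end{proof}

A sequence $c_n\to X_0$ in $L^1$ is \emph{admissible} if the $c_n$ are smooth with a common constant. Such sequences exist under {\bf(H1)}. Indeed, $Y=X_0-h^kX_k$ has divergence in $L^1_tL^\infty_x$. Regularize $Y$ by the Hodge heat semigroup, which commutes with the divergence, and regularize $h$ by $P_s$. Mollify both in time and put $c_n=Y_n+h_n^kX_k$. Then
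\begin{equation}\label{Can}
\Div c_n=f_n+X_kh_n^k,\qquad f_n\to f\text{ in }L^1,\qquad h_n\to h\text{ in }L^2,
\end{equation}
and the common constant is at most $C(1+K)$.

\section{Proof of the Main Theorem}

We first show that Proposition \ref{Fisher} applies to a solution restricted to an arbitrary event.

\begin{lemma}\label{Cond}
Let $x_t$ satisfy {\bf(A)}, with any initial law. Let $A$ be an event such that the measures $P(A\cap\{x_t\in\cdot\})$ have uniformly bounded densities $\rho_t$. Then $\rho$ satisfies \eqref{FP} for some $j$.
\end{lemma}

\begin{proof}
Let $H_t=P(A|\mathcal F_t)$ and $\dif\langle H,W^k\rangle=\zeta^k\dif t$. Apply It\^o's formula to $(H+a)\log(H+a)$. The jumps contribute a nonnegative amount, by convexity. Letting $a\to0$ gives $\E\int_0^T|\zeta|^2/H\,\dif t\le2/e$.

Multiply the identity in {\bf(A)} by $1_A$ and take expectations. This gives the equation in \eqref{FP}, with $\int\varphi\,j_k(t)\dif\nu=\E[\zeta^k_t\varphi(x_t)]$. Since $\E[H_t\varphi^2(x_t)]=\int\varphi^2\rho_t\dif\nu$, the Cauchy--Schwarz inequality shows that $j$ is a function and that $\int|j(t)|^2/\rho_t\,\dif\nu\le\E[|\zeta_t|^2/H_t]$.
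\end{proof}

The next lemma is the key estimate. Given a solution $x_t$, enlarge the probability space by an $\mathcal F_0$-measurable point $y_0$. Its conditional law, given the original $\sigma$-field, is the heat kernel at time $\eps^2$ centred at $x_0$. Then $y_0$ has law $\nu$, its conditional density is $O(\eps^{-d})$, and $\E\dist^2(x_0,y_0)\lesssim\eps^2$.

\begin{lemma}\label{Key}
Let $X_0$ and $\hat X_0$ satisfy {\bf(H1)}, with constant at most $K$, and {\bf(H2)}. Let $x_t$ be a regular solution with drift $\hat X_0$, and let $A,L$ satisfy \eqref{Comp}. Let $c$ be smooth with constant $K$ and flow $\Phi$. Then for each $t\le T$,
$$
P\big(\dist(x_t,\Phi_t(y_0))\ge\sqrt\eps\big)\le P(A^c)+\frac{C_1}L+\varpi(\eps)+\frac{C_2}\eps\big(\|\hat X_0-X_0\|_1+\|c-X_0\|_1\big).
$$
Here $C_1$ depends only on $M,X_1,\dots,X_m,T,K$. The constant $C_2$ and the function $\varpi$, which tends to zero with $\eps$, depend in addition only on $L$ and $X_0$.
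\end{lemma}

\begin{proof}
Put $y_t=\Phi_t(y_0)$, let $J_t$ be the Jacobian of $\Phi_t$, and let
$$
A'=A\cap\Big\{\sup_tJ_t(y_0)^{-1}\le L\Big\}.
$$
By Lemma \ref{Mom}, $P(A\setminus A')\le C_1/L$. For $\varphi\ge0$, integration in $y_0$ and a change of variables give
$$
\E[1_{A'}\varphi(x_t,y_t)]\lesssim\eps^{-d}L\,\E\Big[1_A\int_M\varphi(x_t,y)\nu(\dif y)\Big]\le\eps^{-d}L^2\int_{M\times M}\varphi.
$$
Thus the law of $(x_t,y_t)$ restricted to $A'$ has a bounded density $\rho_t$. We also have $\rho_0\lesssim\eps^{-d}$, and both marginals of $\rho_t$ are at most $L$.

The pair solves the equation on $M\times M$ with noise fields $Z_k$ and drift $B=\hat X_0\oplus c$. On a function of only one of the two variables, $Z_k$ acts as $X_k$. Hence $B$ satisfies {\bf(H2)} relative to the $Z_k$, and it satisfies {\bf(H1)} with constant at most $4K$. Lemma \ref{Cond} and Proposition \ref{Fisher}, applied on $M\times M$, give
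\begin{equation}\label{Ilog}
\cI(\rho)\lesssim\log\frac1\eps.
\end{equation}

Apply Lemma \ref{Metric} to $X_0$ with $\delta=L^{-2}$, and let $\ell_i$ be the function $\ell$ associated with $\fg_i$. The differences $\ell_i-\ell_{i'}$ are bounded uniformly in $\eps$, and so is $\int\ell_i\rho_0$. Use $\ell_i$ as a test function in \eqref{FP} on $I_i\cap[0,t]$. By \eqref{Ell}, the terms containing $Z_kZ_k\ell_i$ and $j_kZ_k\ell_i$ are $O(1)$. Also,
$$
|B\ell_i-(X_0\oplus X_0)\ell_i|\lesssim\eps^{-1}\big(|\hat X_0-X_0|(x)+|c-X_0|(y)\big).
$$
We now use Lemma \ref{Two} and \eqref{Ilog}, and sum over $i$:
$$
\int\ell_1\rho_t\le\Big(\frac{C_d}L+o(1)\Big)\log\frac1\eps+C\Big(\log\frac1\eps\Big)^{1/2}+\frac C\eps\big(\|\hat X_0-X_0\|_1+\|c-X_0\|_1\big).
$$
For small $\eps$, we have $\ell_1\ge\frac12\log\frac1\eps$ wherever $\dist(x,y)\ge\sqrt\eps$. Markov's inequality finishes the proof.
\end{proof}

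\begin{proof}[Proof of Theorem \ref{Main}]
Let $c_n$ be any admissible sequence, with flows $\Phi^n$ and Jacobians $J^n$. For an initial point $x_0$ of law $\nu$, put $x^n_t=\Phi^n_t(x_0)$. This process satisfies \eqref{Comp} with
$$
A_n=\Big\{\sup_tJ^n_t(x_0)^{-1}\le L\Big\},\qquad P(A_n^c)\le C/L.
$$

\emph{Step 1: convergence and uniqueness.} Apply Lemma \ref{Key} to $x^n$ and to $x^{n'}$, with the same $y_0$ and with $c=c_l$. Use the triangle inequality. Let $n,n',l\to\infty$, then $\eps\to0$, and finally $L\to\infty$. We find that $x^n_t$ is Cauchy in probability for each $t$.

If $\hat x$ is a regular solution with drift $X_0$, the same argument applies with $\hat x$ in place of $x^{n'}$. It shows that $\Phi^n_t(\hat x_0)\to\hat x_t$ in probability. This will give (i) once the limit of $\Phi^n$ is known to be a flow.

\emph{Step 2: existence.} Work on $\Omega\times M$, and write the It\^o equation for $x^n$ in an embedding of $M$. The terms involving the $X_k$ are Cauchy in probability, uniformly in $t$, by Step 1 and Doob's inequality. The same is true of $\int_0^tc_l(s,x^n_s)\dif s$ for fixed $l$. Moreover,
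\begin{equation}\label{Dr}
\E\Big[1_{A_n}\int_0^T|c_n-c_l|(s,x_s^n)\dif s\Big]\le L\|c_n-c_l\|_1.
\end{equation}
Hence $x^n$ converges in probability, uniformly in $t$, to a continuous adapted process $x$.

Let $H$ be a weak-$*$ limit point of $1_{A_n}$. Then $0\le H\le1$ and $\E H\ge1-C/L$. For continuous $\varphi\ge0$ we have $\E[H\varphi(x_t)]\le L\int\varphi\,\dif\nu$. So $x$ satisfies {\bf(B)}, with $A=\{H\ge\frac12\}$ and constant $2L$. The analogue of \eqref{Dr} for $x$ and $X_0-c_l$ now identifies the limit of the drift terms, and {\bf(A)} follows.

This proves existence and (i). In particular, the limit does not depend on the admissible sequence. For (iii), choose a smooth drift $c_n$ within $1/n$ of $X_0^n$ in $L^1$, with a constant independent of $n$, whose flow is within $1/n$ of that of $X_0^n$ in measure. The sequence $c_n$ is admissible for $X_0$, and (iii) follows.

\emph{Step 3: the Jacobian.} Take $c_n$ as in \eqref{Can}. Let $A,L$ satisfy \eqref{Comp} for $x$. For any event $A'\subset A$, the density $\rho$ of $x_t$ restricted to $A'$ is at most $L$. By Lemma \ref{Cond} and Proposition \ref{Fisher}, $\|X_k\rho\|_2^2\le L\,\cI(\rho)\le CL$.

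Let $G$ and $g_k$ be smooth. Split $A$ according to the sign of the integral below, and integrate by parts against the two densities. We obtain
$$
\E\Big[1_A\Big|\int_0^t(G+X_kg_k)(s,x_s)\dif s\Big|\Big]\le C_L\Big(\|G\|_1+\sum_k\|g_k\|_2\Big).
$$
The same bound holds for $x^n$ on $A_n$, uniformly in $n$. So the first integral in \eqref{Jac} is well defined. Comparison with $f_l+X_kh^k_l$ for a fixed large $l$ shows that it is the limit in probability of $\int_0^t\Div c_n(s,x^n_s)\dif s$. The Stratonovich integrals converge by Step 2. Thus $J^n_t\to J_t$ in probability. By Lemma \ref{Mom}, the convergence holds in every $L^q(\Omega\times M)$, $q<\infty$, and $J_t$ has the stated moments.

\emph{Step 4: invertibility.} The inverse of $\Phi^n_t$ is the flow at time $t$ of the equation with drift $-c_n(t-s,\cdot)$, driven by the Brownian motion $W_{t-s}-W_t$ \cite{Ku}. The drift $-X_0(t-s,\cdot)$ satisfies {\bf(H1)} and {\bf(H2)} on $[0,t]$. By Step 1, $(\Phi^n_t)^{-1}$ converges in measure to a map $\Psi$. Passing to the limit in the change of variables formula gives, almost surely and for all $\varphi,\psi\in C(M)$,
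$$
\int_M\varphi(\Psi(x))\psi(x)\nu(\dif x)=\int_M\varphi(x)\psi(x_t(x))J_t(x)\nu(\dif x).
$$
In other words, the image of $\nu$ under $x\mapsto(\Psi(x),x)$ equals the image of $J_t\nu$ under $x\mapsto(x,x_t(x))$. Since $J_t>0$, both $x_t\circ\Psi$ and $\Psi\circ x_t$ are the identity almost everywhere, and $\Psi$ maps $\nu$ to $J_t\nu$. This is (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Hor}]
The subelliptic estimate of Rothschild and Stein \cite{RS} states that
$$
\|\varphi\|_{H^{1/r}(M)}\lesssim\|\varphi\|_{L^2(M)}+\sum_k\|X_k\varphi\|_{L^2(M)}.
$$
By the Hahn--Banach theorem, each element of $L^2_tH^{-1/r}_x$ has the form $g_0+X_kg_k$ with $g_0,g_k\in L^2$. So {\bf(H2)} holds with $\mu=0$ for all drifts in $L^1_tW^{1,1}_x+L^2_tH^{1-1/r}_x$. This covers $p=1$ and $p=2$.

For $1<p<2$ and $\theta=2(p-1)/p$, real interpolation \cite{BL} gives
$$
L^p_tW^{\alpha_p,p}_x=\big(L^1_tB^1_{1,1},\,L^2_tH^{1-1/r}\big)_{\theta,p}.
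$$
Since $B^1_{1,1}\subset W^{1,1}$, this space is contained in the sum above.
\end{proof}

\section{Optimality of the Exponents}

We prove Theorem \ref{Sharp}, assuming as we may that $\alpha>-1$. The drift consists of stages that accumulate at $t=0$. Each stage first turns the difference of two solutions out of $\mathcal D^{r-1}$. It then amplifies the difference, in a time too short for the noise to average the drift.

\subsection{A random divergence-free field}

Choose a chart containing the ball $B_2\subset\R^d$, in which $\nu$ is a multiple of Lebesgue measure. Choose a frame $Y_1,\dots,Y_d$ with weights $1=w_1\le\dots\le w_d$, as follows.
\begin{itemize}
\item If $r\ge2$, place the chart in the given open set, in a region where all $\mathcal D^j$ have constant rank. Take a frame adapted to this flag, and let $w_i$ be the first $j$ with $Y_i\in\mathcal D^j$. Then $w_d=r$.
\item If $r=1$, take $Y_i=\partial_i$, with $w_i=2$ for $i\ge2$.
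\end{itemize}
In both cases $[Y_i,Y_j]$ is a combination of the $Y_l$ with $w_l\le w_i+w_j$. Let $\vartheta_x$ be the covector with $\vartheta_x(Y_i)=\delta_{id}$. We cut off the $X_k$ and $Y_i$ outside $B_1$ and work in $\R^d$. This does not affect solutions that stay in $B_1$.

If the chart is small, the relation $x=\exp(u^iY_i)a$ defines smooth coordinates $u=\Theta_a(x)=-\Theta_x(a)$ for $a\in B_{3/4}$ and $x$ near $a$. For small $\eps$ put $\kappa=\eps^{1/w_d}$, so that $\eps\le\kappa^2$. Put $v^i=\kappa^{-w_i}\Theta^i_a(x)$, and call $\{x:\max_i|v^i|<1\}$ the \emph{box} at $a$. On this box, in the coordinates $v$ and uniformly in $a$ and $\eps$,
\begin{equation}\label{Priv}
\kappa^{w_j}Y_j\text{ is bounded in every }C^n,\qquad\eps Y_d=\partial_{v^d}+O(\kappa).
\end{equation}

This is the familiar fact that exponential coordinates are privileged \cite{RS,Be}. To check it, write $\partial_{u^j}=E_{ij}(u)Y_i$. The Taylor expansion of the differential of the exponential is $\sum_n(-\mathrm{ad}_{u^lY_l})^nY_j/(n+1)!$. Hence $E(0)$ is the identity, and the Taylor series of $E_{ij}$ contains only monomials of weight at least $w_i-w_j$. The inverse matrix has the same two properties, and \eqref{Priv} follows by rescaling.

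If $x$ and $x'=x+z$ lie in a common box, Taylor's formula for $\Theta^d_a$ gives
\begin{equation}\label{Box}
|\vartheta_x(z)|\le2\eps+C\kappa|z|.
\end{equation}

Fix a nonzero $\zeta\in C_c^\infty((-1,1)^d)$ and a white noise $\xi$ on $B_{1/2}$. With $Q=\sum_iw_i$, define the smooth Gaussian fields
\begin{gather*}
\psi(x)=\eps\kappa^{-Q/2}\int\zeta(v(a,x))\,\xi(\dif a),\qquad\phi=Y_d\psi,\\
\beta^i=\partial_j\big(\psi(Y_1^iY_d^j-Y_d^iY_1^j)\big).
\end{gather*}
The field $\beta$ is divergence-free and supported in $B_{3/4}$. It equals $\phi Y_1-(Y_1\psi)Y_d$ plus $\psi$ times a fixed smooth vector field.

For each $x$, the set of $a$ whose box contains $x$ has volume $O(\kappa^Q)$. By \eqref{Priv}, $\phi(x)$ has variance bounded below for $x\in B_{1/4}$. Also by \eqref{Priv}, each of the fields
\begin{equation}\label{List}
\phi,\quad\kappa Y_1\phi,\quad\eps\nabla\phi,\quad\eps^{1/r}X_k\phi,\quad\eps^{2/r}X_kX_k\phi,\quad\frac\kappa\eps(\beta-\phi Y_1)
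\end{equation}
has variance $O(1)$, and its gradient has variance $O(\eps^{-2})$. Sobolev's inequality on cubes of side $\eps$ shows that the supremum of each field has $q$-th moment $O(\eps^{-d})$, for every $q>d$. Interpolating between $W^{-1,p}$ and $W^{1,p}$, we also get
\begin{equation}\label{Norm}
\E\|\beta\|_{W^{\alpha,p}}^p\lesssim\eps^{-\alpha p}.
\end{equation}

Since $\alpha<\alpha_p$, we can fix $\theta>0$ so small that
\begin{equation}\label{Theta}
12\theta\le1/w_d,\qquad p(1-\alpha)>(p-1)(2/r+12\theta)+5p\theta.
\end{equation}

\subsection{One stage}

Let $x_t,x'_t$ be two solutions with the same Brownian motion, and put $z_t=x'_t-x_t$. The drifts below are random and independent of $W$, and probabilities include their randomness.

Let $G$ be uniformly distributed in the unit ball of traceless matrices. Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. The field
$$
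c_G^i=d^{-1}\partial_j\big(\chi\,((Gx)^ix^j-(Gx)^jx^i)\big)
$$
is divergence-free and equals $Gx$ on $B_{3/4}$.

\begin{lemma}\label{Turn}
There is $R\in(0,\frac18)$ with the following property. Let $x_0\ne x'_0$ lie in $B_R$, and use the drift $c_G$ for the time $t=\eps^\theta$. With probability $1-O(\eps^\theta)$, the final points lie in $B_{1/4}$ and
$$
|z_t|\le2|z_0|,\qquad|\vartheta_{x_t}(z_t)|\ge\eps^{2\theta}|z_0|.
$$
\end{lemma}

\begin{proof}
Let $\Xi_s$ be the flow without drift, and put $\eta=\eps^{\theta/4}$. The usual moment bounds \cite{Ku} show that $\sup_{s\le t}\|\Xi_s-\mathrm{id}\|_{C^3(B_{1/2})}\le\eta$ with probability $1-O(\eps^\theta)$. Fix such a path of $W$.

The curves $y=\Xi^{-1}(x)$ and $y'=\Xi^{-1}(x')$ solve
$$
\dot y=B_G(s,y):=(D\Xi_s(y))^{-1}G\,\Xi_s(y).
$$
The field $B_G$ is linear in $G$, and differs from $Gy$ by $O(\eta|G|)$ in $C^2$. This gives the assertions on the final points and on $|z_t|$. Differentiating the equation with respect to $G$ in a unit direction $H$, we find for small $\eps$
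$$
\partial_Hy_t=O(Rt),\qquad\partial_H(y'_t-y_t)=t\big(Hz_0+O(\eta|z_0|)\big).
$$
Hence $F(G)=\vartheta_{x_t}(z_t)$ satisfies
$$
\partial_HF=t\big(\vartheta_0(Hz_0)+O((R+\eta)|z_0|)\big).
$$
Take for $H$ the normalized traceless part of $\vartheta_0\otimes z_0$. Then $\vartheta_0(Hz_0)\ge|\vartheta_0||z_0|/\sqrt2$. If $R$ is small, it follows that $\partial_HF\gtrsim t|z_0|$ for all $G$. Fubini's theorem on lines parallel to $H$ bounds the probability of $\{|F|<\eps^{2\theta}|z_0|\}$ by $O(\eps^\theta)$.
\end{proof}

Put $\tau=\eps^{2/r+12\theta}$ and $S=\eps^{1-5\theta}$.

\begin{lemma}\label{Amp}
Let $x_0,x'_0\in B_{1/4}$ lie in no common box, and use the drift $(S/\tau)\beta$ for the time $\tau$. With probability $1-O(\eps^\theta)$, we have $|z_\tau|\ge\frac12\eps^{1-4\theta}$.
\end{lemma}

\begin{proof}
Put $L=\eps^{-\theta}$ and
$$
\bar z=z_0+S\big(\phi(x'_0)Y_1(x'_0)-\phi(x_0)Y_1(x_0)\big).
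$$
The Gaussian variables $\phi(x_0)$ and $\phi(x'_0)$ are independent, with variances bounded below. So, with probability $1-O(\eps^\theta)$, we have $|\bar z|\ge\eps^\theta S$ and all the fields in \eqref{List} are bounded by $L$. Fix such a realization of $\xi$.

Then $|\beta|\lesssim L$ and $|\beta\cdot\nabla\phi|\lesssim L^2/\kappa$. Recall that $\eps/\kappa\le\kappa\le\eps^{12\theta}$. For $t\le\tau$, It\^o's formula gives
$$
\|\phi(x_t)-\phi(x_0)\|_{L^2(P)}\lesssim L\tau^{1/2}\eps^{-1/r}+L\tau\eps^{-2/r}+L^2S/\kappa\lesssim\eps^{5\theta}.
$$
We also have $\|x_t-x_0\|_{L^2(P)}\lesssim\tau^{1/2}+LS$ and $|\beta-\phi Y_1|\le L\kappa$. Therefore
$$
\|\beta(x_t)-\phi(x_0)Y_1(x_0)\|_{L^2(P)}\lesssim\eps^{5\theta},
$$
and likewise for $x'$.

The noise coefficients are Lipschitz, so $\|z_t\|_{L^2(P)}\lesssim|z_0|+LS$. Their contribution to $z_\tau$ is thus $O(\tau^{1/2}(|z_0|+LS))$ in $L^2(P)$. Altogether,
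$$
\|z_\tau-\bar z\|_{L^2(P)}\lesssim\eps^{5\theta}(|z_0|+S)\lesssim\eps^{5\theta}(|\bar z|+LS)\lesssim\eps^{3\theta}|\bar z|.
$$
Chebyshev's inequality completes the proof.
\end{proof}

A \emph{stage at scale $\eps$} consists of the drift of Lemma \ref{Turn}, followed by an independent drift as in Lemma \ref{Amp}. Suppose that the two points enter the stage in $B_R$, at distance at least $\eps^{1-3\theta}$. If the conclusion of Lemma \ref{Turn} holds, then
$$
|\vartheta_x(z)|\ge\max\{\eps^{1-\theta},\tfrac12\eps^{2\theta}|z|\}
$$
after the first part. For small $\eps$, \eqref{Box} shows that the points lie in no common box. They therefore leave the stage at distance at least $\frac12\eps^{1-4\theta}$, with probability $1-O(\eps^\theta)$.

\subsection{Proof of Theorem \ref{Sharp}}

Choose $q>1$ with $q(1-4\theta)<1-3\theta$, and put $\eps_{j+1}=\eps_j^q$. If $\eps_1$ is small, then $\frac12\eps_{j+1}^{1-4\theta}\ge\eps_j^{1-3\theta}$ for all $j$. Let $t_j=\sum_{i\ge j}(\eps_i^\theta+\tau_i)$, so that $t_1\le T$. On the intervals $(t_{j+1},t_j]$, let $X_0$ consist of independent stages at the scales $\eps_j$. Put $X_0=0$ after $t_1$ and outside the chart.

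By \eqref{Norm}, a stage contributes
$$
O\big(\eps^\theta+\tau(S/\tau)^p\eps^{-\alpha p}\big)
$$
to $\E\int\|X_0\|_{W^{\alpha,p}}^p\dif t$. By \eqref{Theta}, this is bounded by a positive power of $\eps$. Its contribution to $\E\int\|X_0\|_\infty\dif t$ is $O(\eps^\theta+S\eps^{-\theta})$. So $X_0$ almost surely has the required regularity, and $\E\int\|X_0\|_\infty\dif t\to0$ as $\eps_1\to0$.

Let $y$ have law $\nu$. Let $y^{(n)}$ be its image, at time $\eps_n^{1-3\theta}$, under the flow of a fixed smooth divergence-free field equal to $\partial_1$ on $B_R$. Then $y^{(n)}$ also has law $\nu$. Start two solutions on $M$ from $y$ and $y^{(n)}$ at time $t_{n+1}$, and keep them constant before that time.

Suppose that $y\in B_{R/4}$. The probability that either solution leaves $B_R$ before $t_1$ tends to zero with $\eps_1$, uniformly in $n$. The probability that one of the stages $n,n-1,\dots,1$ fails before such an exit is $O(\sum_j\eps_j^\theta)$. Fix $\eps_1$ so that these two probabilities add up to at most $\frac12$.

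Let $\pi_n$ be the conditional probability, given $X_0$, that at time $t_1$ the two solutions lie in $\overline B_R$ at distance at least $\frac12\eps_1^{1-4\theta}$. We have shown that $\E\pi_n\ge\frac12\nu(B_{R/4})$. By Fatou's lemma, applied to $1-\pi_n$, some realization of $X_0$ has the required regularity and satisfies $\limsup_n\pi_n>0$. Fix this realization.

The drift is divergence-free, and it is smooth in $x$ and piecewise constant in time after $t_{n+1}$. By the maximum principle for the Fokker--Planck equation, the one-point densities of both solutions are bounded uniformly in $n$ and $t$. Since $X_0\in L^1_tC^0_x$, the laws of the two solutions together with $W$ are tight.

Take a limit $(x,x',W)$ along a subsequence on which $\pi_n$ is bounded below. The process $W$ is a Brownian motion for the joint filtration. The coefficients are continuous in $x$, so both $x$ and $x'$ satisfy {\bf(A)}. They inherit the density bound, and hence satisfy {\bf(B)}. Finally, $x_0=x'_0$ has law $\nu$, while the portmanteau theorem gives $P(x_{t_1}\ne x'_{t_1})>0$. \qed

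\begin{thebibliography}{99}

\bibitem{Al} Alberti, G.: Rank one property for derivatives of functions with bounded variation. Proc. Roy. Soc. Edinburgh Sect. A 123 (1993), 239--274.

\bibitem{Am} Ambrosio, L.: Transport equation and Cauchy problem for $BV$ vector fields. Invent. Math. 158 (2004), 227--260.

\bibitem{AT} Ambrosio, L. and Trevisan, D.: Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. Anal. PDE 7 (2014), 1179--1234.

\bibitem{BGL} Bakry, D., Gentil, I. and Ledoux, M.: Analysis and geometry of Markov diffusion operators. Springer, 2014.

\bibitem{Be} Bella\"iche, A.: The tangent space in sub-Riemannian geometry. In: Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996, 1--78.

\bibitem{BL} Bergh, J. and L\"ofstr\"om, J.: Interpolation spaces. Springer, 1976.

\bibitem{Ch} Chaudru de Raynal, P.-E.: Strong existence and uniqueness for stochastic differential equation with H\"older drift and degenerate noise. arXiv:1205.6688.

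\bibitem{CHM} Chaudru de Raynal, P.-E., Honor\'e, I. and Menozzi, S.: Strong regularization by Brownian noise propagating through a weak H\"ormander structure. arXiv:1810.12225.

\bibitem{CD} Crippa, G. and De Lellis, C.: Estimates and regularity results for the DiPerna--Lions flow. J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{De} Depauw, N.: Non unicit\'e des solutions born\'ees pour un champ de vecteurs $BV$ en dehors d'un hyperplan. C. R. Math. Acad. Sci. Paris 337 (2003), 249--252.

\bibitem{DL} DiPerna, R.J. and Lions, P.-L.: Ordinary differential equations, transport theory and Sobolev spaces. Invent. Math. 98 (1989), 511--547.

\bibitem{FLT} Fang, S., Luo, D. and Thalmaier, A.: Stochastic differential equations with coefficients in Sobolev spaces. arXiv:1001.3007.

\bibitem{Fi} Figalli, A.: Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients. J. Funct. Anal. 254 (2008), 109--153.

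\bibitem{FGP} Flandoli, F., Gubinelli, M. and Priola, E.: Well-posedness of the transport equation by stochastic perturbation. Invent. Math. 180 (2010), 1--53.

\bibitem{Fo} F\"ollmer, H.: An entropy approach to the time reversal of diffusion processes. Lecture Notes in Control and Inform. Sci. 69, Springer, 1985, 156--163.

\bibitem{FHM} Fournier, N., Hauray, M. and Mischler, S.: Propagation of chaos for the 2D viscous vortex model. J. Eur. Math. Soc. 16 (2014), 1423--1466.

\bibitem{HR} Hess-Childs, E. and Rowan, K.: Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

\bibitem{Ja} Jabin, P.-E.: Differential equations with singular fields. J. Math. Pures Appl. 94 (2010), 597--621.

\bibitem{KV} Kipnis, C. and Varadhan, S.R.S.: Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. Comm. Math. Phys. 104 (1986), 1--19.

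\bibitem{KR} Krylov, N.V. and R\"ockner, M.: Strong solutions of stochastic equations with singular time dependent drift. Probab. Theory Related Fields 131 (2005), 154--196.

\bibitem{Ku} Kunita, H.: Stochastic flows and stochastic differential equations. Cambridge University Press, 1990.

\bibitem{LL} Le Bris, C. and Lions, P.-L.: Existence and uniqueness of solutions to Fokker--Planck type equations with irregular coefficients. Comm. Partial Differential Equations 33 (2008), 1272--1317.

\bibitem{LiLuo} Li, H. and Luo, D.: Quasi-invariant flow generated by Stratonovich SDE with BV drift coefficients. arXiv:1007.0167.

\bibitem{Na} Nam, K.: Hypoelliptic diffusions with singular drifts. arXiv:1806.10172.

\bibitem{Ng} Nguyen, Q.-H.: Quantitative estimates for regular Lagrangian flows with $BV$ vector fields. Comm. Pure Appl. Math. 74 (2021), 1129--1192.

\bibitem{PS} Punshon-Smith, S.: Renormalized solutions to stochastic continuity equations with rough coefficients. arXiv:1710.06041.

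\bibitem{RS} Rothschild, L.P. and Stein, E.M.: Hypoelliptic differential operators and nilpotent groups. Acta Math. 137 (1976), 247--320.

\bibitem{Ta} Taylor, M.E.: Pseudodifferential operators. Princeton University Press, 1981.

\bibitem{Tr} Trevisan, D.: Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients. Electron. J. Probab. 21 (2016), no. 22.

\bibitem{Ve} Veretennikov, A.Yu.: On strong solutions and explicit formulas for solutions of stochastic integral equations. Math. USSR Sb. 39 (1981), 387--403.

\bibitem{Zh} Zhang, X.: Quasi invariant stochastic flows of SDEs with non-smooth drifts on Riemannian manifolds. arXiv preprint, July 2010.

\bibitem{Zh2} Zhang, X.: Well-posedness and large deviation for degenerate SDEs with Sobolev coefficients. arXiv:1002.4297.

\bibitem{Zv} Zvonkin, A.K.: A transformation of the phase space of a diffusion process that removes the drift. Math. USSR Sb. 22 (1974), 129--149.

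\end{thebibliography}
\end{document}
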